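\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{Lconj}[Lthm]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Ss}{SS}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ad}{ad}

\title{Nowhere vanishing 1-forms and smooth maps to abelian varieties: the sharp range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14J10. Secondary: 14D06, 14K05, 53D45.}

\begin{document}

\begin{abstract}
For every abelian variety $A$, we determine the exact range of dimensions in which a map $X\to A$ pulling back a $1$-form without zeros must be smooth over a nonzero quotient of $A$. For simple $A$ there is no restriction, as Hao conjectured. We also prove the Hao--Schreieder conjecture for $n$-folds whose Albanese variety has no simple factor of dimension less than $(n-1)/2$.
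\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth morphism onto a nonzero abelian variety produces $1$-forms without zeros. Popa and Schnell \cite{PS14} showed that varieties of general type carry no such forms, and two conjectures describe how far a converse should hold.

\begin{Lconj}[{\cite[Conjecture 1.5]{Hao}}]\label{conj:Hao}
A morphism $f:X\to A$ from a smooth projective variety to a simple abelian variety is smooth if and only if $f^*\omega$ has no zeros for some $\omega\in H^0(A,\Omega^1_A)$.
\end{Lconj}

\begin{Lconj}[{\cite[Conjecture 1.7]{HS21}}]\label{conj:HS}
A smooth projective variety carrying a $1$-form without zeros has a smooth projective birational model with a smooth morphism onto a nonzero abelian variety.
\end{Lconj}

Both hold for $3$-folds \cite{HS21}. Following \cite{Hao,CCH}, Conjecture~\ref{conj:HS} was proved for varieties admitting a good minimal model, and Conjecture~\ref{conj:Hao} for smooth good minimal models \cite{Chu24,HWZ}. Du, Hao, Li and Wang \cite{DHLW} obtain Conjecture~\ref{conj:Hao} under additional hypotheses on the fibers. The closest work to ours is that of Church \cite{Chu25}. He proves Conjecture~\ref{conj:Hao} for $4$-folds. He also proves Conjecture~\ref{conj:HS} for $4$-folds whose Albanese variety has no elliptic factor, the birational map being a sequence of smooth blow-downs.

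We extend Church's two results to their optimal range. Set
\[
\delta(A)=\min\{\dim B_1+\dim B_2 : B_1,B_2\subset A \text{ simple and not isogenous}\},
\]
with $\delta(A)=\infty$ if $A$ is isogenous to a power of a simple abelian variety.

\begin{Lthm}[= Theorem~\ref{thm:main}]\label{intro:main}
Let $f:X\to A$ be a holomorphic map from a compact K\"ahler manifold to an abelian variety, with $\dim X\le\delta(A)$. The following are equivalent:
\begin{enumerate}
\item[(a)] $f^*\omega$ has no zeros for some $\omega\in H^0(A,\Omega^1_A)$;
\item[(b)] $q\circ f$ is smooth for some quotient $q:A\to S$ with $\dim S>0$.
\end{enumerate}
\end{Lthm}

Thus Conjecture~\ref{conj:Hao} holds in every dimension. Also, the blow-downs in Church's second theorem are unnecessary, because $\delta(A)\ge4$ when $A$ has no elliptic factor. A variant of an example of Schreieder and Yang \cite{SY} shows that the bound is sharp for every $A$.

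\begin{Lthm}[= Theorem~\ref{thm:sharp}]
For every $A$ and every $n>\delta(A)$, there is a smooth projective $n$-fold $X\to A$ satisfying (a) which has no smooth morphism onto a nonzero abelian variety. If $A$ has no elliptic factor, $X$ can be chosen to admit no smooth blow-down.
\end{Lthm}

In particular, Church's blow-down theorem fails for $5$-folds. Its birational consequence remains true in the first dimension beyond the bound.

\begin{Lthm}[see Theorem~\ref{thm:bir}]\label{intro:bir}
Conjecture~\ref{conj:HS} holds for an $n$-fold $X$ if every simple factor of $\Alb_X$ has dimension at least $(n-1)/2$. In particular it holds for $5$-folds whose Albanese variety has no elliptic factor. It also holds for $4$-folds whose Albanese variety does not contain two non-isogenous elliptic curves.
\end{Lthm}

In fact we treat all of $n=\delta(\Alb_X)+1$ apart from one configuration, which requires $n\ge6$. In that configuration we obtain the conclusion only after a finite \'etale cover. We do not claim that the range in Theorem~\ref{intro:bir} is optimal.

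The proofs have two parts. Singular fibers can be invisible to cohomology \cite{CKSW}, so we detect them by counting holomorphic sections over a sphere. Such counts go back to \cite{Sei97,LMP}, and our main tool is the blow-up correspondence of Hu, Li and Ruan \cite{HLR}. We combine this with conormal varieties, used as in \cite{HK05,DHL}. The second part concerns conic fibrations whose critical locus splits into two disjoint pieces. A multiplicity estimate of Noether--Fano type and the extension theorem for adjoint divisors allow us to remove one of the pieces.

\textbf{Conventions.} We work over $\CC$, and manifolds are connected. Simple abelian varieties are nonzero. A \emph{smooth blow-down} is the inverse of the blow-up of a smooth projective variety along a smooth center of codimension at least $2$.

\section{Sections over a sphere}

A \emph{fibration over $S^2$} is a closed almost complex manifold $(P,J)$ with a surjective $J$-holomorphic map $\pi:P\to S^2$, such that $J$ is compatible with some symplectic form and is integrable near $P_0=\pi^{-1}(0)$.

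We take $H_2(P,\Z)$ modulo torsion, and write $\beta\ge0$ if every symplectic form taming $J$ is nonnegative on $\beta$. Taming is an open condition. Hence this is a partial order, a class $\beta>0$ has positive area, and only finitely many classes lie between $0$ and $\beta$. The \emph{degree} of $\beta$ is that of $\pi_*\beta$; it is nonnegative if $\beta\ge0$.

All Gromov--Witten invariants below are connected and of genus $0$, and descendants are allowed. By deformation invariance, a class with a nonzero absolute or relative invariant is $\ge0$. Let $\cG(P)$ be the set of classes of degree $1$ with a nonzero invariant.

Let $\iota:W\hookrightarrow P_0$ be a compact complex submanifold of codimension $r\ge1$ in $P$. Let $b:\tilde P\to P$ be the blow-up, $D=b^{-1}(W)$, and $Q=\PP(N_{W/P}\oplus\cO_W)$. Then $\tilde P$ is a fibration over $S^2$, and the maps from $\tilde P$ and $Q$ to $P$ preserve the order.

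We use the \emph{degeneration formula} \cite{LR01}, with descendants as in \cite{HLR}. It expresses an invariant of $P$ in class $\sigma$ as a sum over bipartite trees. Each vertex carries a class on $\tilde P$ or on $Q$, and the images of these classes add up to $\sigma$. The marked points are distributed among the vertices, and each edge carries a contact order with $D$. A tree contributes a nonzero combinatorial factor times the product of the relative invariants of $(\tilde P,D)$ and $(Q,D)$ at its vertices, with the diagonal of $D$ inserted at each edge. An insertion may be pulled back to both sides. An insertion $\iota_*\eta$ may instead be \emph{placed on $Q$}, meaning that it is taken to be zero on $\tilde P$ and $\iota_*\eta$ on the zero section of $Q$. If $\sigma$ has degree $1$, exactly one vertex has degree $1$. It lies on $\tilde P$, and we call it the \emph{main vertex}.

Let $\cR$ be the set of classes $\tau$ of degree $1$ on $\tilde P$ which have a nonzero relative invariant whose interior insertions are descendants of classes from $P$. Note that $D\cdot\tau\ge0$ for $\tau\in\cR$. The next statement is a form of the correspondence of \cite{HLR}, and we prove it by their triangularity argument.

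\begin{prop}\label{prop:blowup}
\begin{enumerate}
\item Every $\sigma\in\cG(P)$ satisfies $\sigma\ge b_*\tau$ for some $\tau\in\cR$. Every $\tilde\sigma\in\cG(\tilde P)$ satisfies $\tilde\sigma\ge\tau$ for some $\tau\in\cR$.
\item For every $\tau\in\cR$ there are $\sigma\in\cG(P)$ and $\tilde\sigma\in\cG(\tilde P)$ with $\sigma\le b_*\tau$ and $\tilde\sigma\le\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take the class of the main vertex in a nonzero term of the degeneration formula. For the second claim, degenerate $\tilde P$ along $D$. Write each insertion as the sum of a class from $P$ and a class pushed forward from $D$, and place the latter on the projective bundle.

(2) The claim about $\tilde\sigma$ follows from the claim about $\sigma$ applied to $D\subset\tilde P$. So it suffices to show that a minimal element $\sigma$ of $b_*\cR$ lies in $\cG(P)$.

Consider a contributing tree for $\sigma$. By minimality, every vertex other than the main one has image $0$ in $H_2(P)$. On $\tilde P$ such a class is a nonnegative multiple of a line in a fiber of $D\to W$. It meets $D$ nonpositively, so it can have no edge. Hence all the other vertices are fiber classes on $Q$, each with a single edge.

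Fix a homogeneous basis of $H^*(W,\Q)$ containing $1$, and let $\xi=c_1(\cO_D(1))$. A contact condition is a pair $(\mu,\xi^j\eta)$, where $\mu\ge1$ is the contact order, $0\le j<r$, and $\eta$ is in the basis. Its \emph{size} is $r\mu+j-1$, which determines $\mu$ and $j$. Call the condition \emph{trivial} if its size is $0$ and $\eta=1$. Among the nonzero relative invariants defining $\cR$ whose class maps to $\sigma$, choose one, $I$, which minimizes lexicographically
\begin{enumerate}
\item[(i)] the number of interior insertions,
\item[(ii)] the total size of the contact conditions,
\item[(iii)] the number of nontrivial contact conditions.
\end{enumerate}
Form the invariant of $P$ in class $\sigma$ with the interior insertions of $I$, together with one insertion $\psi^{r(\mu-1)+j}\iota_*\eta$ for each nontrivial condition $(\mu,\xi^j\eta)$ of $I$. Degenerate it, placing the new insertions on $Q$.

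By (i), all the old insertions must go to the main vertex. Consider a vertex on $Q$ with contact order $\mu'$ which carries a set $M$ of new insertions. It imposes on the main vertex a class $\theta\prod_{i\in M}\eta_i$ with $\theta\in H^{2e}(D)$. The moduli space of maps to a fiber $(\PP^r,\PP^{r-1})$ has virtual dimension $r\mu'+r-2+|M|$, which gives
\[
r\mu'+e-1=\sum_{i\in M}(r\mu_i+j_i-1).
\]
So the total size at the main vertex is at most that of $I$. By (ii), only the term $\xi^e$ of $\theta$ can contribute, and only when $e<r$. A vertex with $M=\varnothing$ imposes a trivial condition. By (iii), no vertex has $|M|\ge2$.

A vertex with $|M|=1$ returns the original condition. Its coefficient is a positive multiple of the invariant $\langle\psi^{r(\mu-1)+j}[\mathrm{pt}]\mid(\mu,\xi^{r-1-j})\rangle$ of $(\PP^r,\PP^{r-1})$, which is nonzero by \cite[\S7]{HLR}. If $r=1$, the number of trivial conditions is determined by $D\cdot\sigma$. If $r>1$ there are none, and the contact orders determine the class of the main vertex. Therefore our invariant of $P$ is a nonzero multiple of $I$.
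\end{proof}

\begin{thm}\label{thm:sections}
Suppose that $\sigma_0$ is a minimal element of $\cG(P)$ and that $\langle[\mathrm{pt}]\rangle_{\sigma_0}\ne0$. Then $\pi$ has no critical point on $P_0$.
\end{thm}

\begin{proof}
Suppose $x\in P_0$ is critical. Let $b:P'\to P$ be the blow-up of $x$, with exceptional divisor $E$. Degenerate $\langle[\mathrm{pt}]\rangle_{\sigma_0}$, placing the point on $Q$. The main vertex then has an edge, so there is $\tau\in\cR$ with $b_*\tau\le\sigma_0$ and $E\cdot\tau\ge1$.

Choose a sequence $c:P''\to P'$ of blow-ups with smooth centers over $0$ such that every component of $P''_0$ is smooth. Proposition~\ref{prop:blowup}, applied at each step, gives $\sigma''\in\cG(P'')$ with $c_*\sigma''\le\tau$. We may take $\sigma''$ minimal in $\cG(P'')$. Going back down, it gives $\sigma\in\cG(P)$ with
\[
\sigma\le b_*c_*\sigma''\le b_*\tau\le\sigma_0 .
\]
These are equalities by the minimality of $\sigma_0$. Thus $\tau-c_*\sigma''$ is a nonnegative multiple of a line in $E$, and $c^*E\cdot\sigma''\ge E\cdot\tau\ge1$.

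Now apply the proposition with $W$ a component of $P_0''$. Since $\sigma''$ is minimal, it lies in the corresponding set $\cR$, so $W\cdot\sigma''\ge0$. As $x$ is critical, the divisor $P_0''-2c^*E$ is effective. Hence $1=P''_0\cdot\sigma''\ge2$, a contradiction.
\end{proof}

\section{Smoothness in higher codimension}

\begin{prop}\label{prop:purity}
Let $g=(z,t):V\to\Delta^2$ be a proper holomorphic map from a K\"ahler manifold to a bidisc. If $t$ is smooth and $g$ is smooth over $\Delta^2\setminus\{0\}$, then $g$ is smooth.
\end{prop}

\begin{proof}
The general fiber $F$ is connected because $\Delta^2\setminus\{0\}$ is simply connected. Realize $S^2$ as the smooth boundary of a small convex body in $\CC\times\mathbb R_{\ge0}\subset\CC^2$ which meets $\{t=0\}$ in a disc centered at $0$. Use $z$ as the complex coordinate on that disc. Then $P=g^{-1}(S^2)$ is a closed manifold, equal to $\{t=0\}$ near $P_0$.

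Let $\omega_V$ be a K\"ahler form, and put $\Omega=\omega_V|_P+R\pi^*\omega_{S^2}$ with $R\gg0$. Away from $P_0$, define $J$ to be the given complex structure on the fibers and the lift of that of $S^2$ on their $\omega_V$-orthogonal complements. Near $P_0$ this is the structure induced from $V$. So $J$ extends over $P_0$, and it is compatible with $\Omega$.

Translate the sphere in the positive $t$-direction, and then shrink it to a point within $\{\operatorname{Re}t>0\}$. All these maps $S^2\to\Delta^2$ are transverse to $g$. For $R\gg0$ the same formula defines a symplectic form on each pullback of $V$. Indeed, it is K\"ahler near $P_0$ at the start of the homotopy, and the rest is a compact family of submersions with symplectic fibers.

Thus $(P,\Omega)$ deforms, within its cohomology class, to the product $F\times S^2$. For $\sigma_0=[\mathrm{pt}\times S^2]$ we obtain $\langle[\mathrm{pt}]\rangle_{\sigma_0}=1$, and no class in $\cG(P)$ has smaller area. By Theorem~\ref{thm:sections}, $z$ has no critical point on $\{t=0\}$.
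\end{proof}

For a proper holomorphic map $f:X\to Y$ of manifolds, put
\[
\Ss(f)=\{(f(x),\eta)\in T^*Y : df_x^*\eta=0\}.
\]
This closed conic subset is isotropic, since the Liouville form pulls back to zero on $\{(x,\eta):df_x^*\eta=0\}$.

\begin{prop}\label{prop:lagrangian}
If $X$ is compact K\"ahler and $Y$ is smooth projective, then every component of $\Ss(f)$ is the conormal variety of a subvariety of $Y$.
\end{prop}

\begin{proof}
Let $m=\dim Y$. We must exclude a component $\Lambda$ of dimension less than $m$. Choose a line bundle $L$ whose sections realize arbitrary $1$-jets at any two distinct points. Put $\Gamma=H^0(Y,L)$ and
\[
I=\{(s,y)\in\Gamma\times Y : s(y)=0,\ ds(y)\in\Ss(f)\otimes L\}.
\]
The image of $I$ in $\Gamma$ is the discriminant of the family of divisors $\{f^*s=0\}$.

The component $I_\Lambda$ over $\Lambda$ has dimension $\dim\Gamma-m-1+\dim\Lambda\le\dim\Gamma-2$. Since $\dim\Ss(f)\le m$, the pairs $(s,y)\in I_\Lambda$ with $(s,y')\in I$ for some $y'\ne y$ form a set of smaller dimension. So for general $(s,y)\in I_\Lambda$, all singular points of $\{f^*s=0\}$ lie over $y$, and the discriminant has codimension at least $2$ near $s$.

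For general $s',s''\in\Gamma$, consider $V=\{f^*(s+zs'+ts'')=0\}\subset X\times\Delta^2$ with $\Delta$ small. Since $s'(y)\ne0$, it is smooth over the $t$-disc. The discriminant of $V\to\Delta^2$ is exactly the origin. This contradicts Proposition~\ref{prop:purity} for a component of $V$.
\end{proof}

Condition (b) of Theorem~\ref{intro:main} is unaffected by translating $f$, by lifting it along an isogeny, or by replacing $A$ with an abelian subvariety containing $f(X)$. This follows from Poincar\'e reducibility.

\begin{prop}\label{prop:types}
Let $f:X\to A$ be a holomorphic map from a compact K\"ahler manifold which satisfies (a) but not (b). Then $\dim f(X)\ge\delta(A)$. If equality holds, then after the above operations:
\begin{enumerate}
\item $A=B_1+B_2$ with $B_1,B_2$ simple and not isogenous, and $f$ is surjective with connected fibers.
\item Let $p_1:A\to A_1=A/B_2$ and $p_2:A\to A_2=A/B_1$ be the quotients, and $V_i=p_i^*H^0(A_i,\Omega^1)$. Each component of $\Ss(f)$ lies in some $A\times V_i$ and is invariant under $\ker p_i$.
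\item The critical locus $C$ of $f$ is the disjoint union of the critical loci $C_i$ of $p_i\circ f$. Moreover $f(C_i)=p_i^{-1}(W_i)$ with $\varnothing\ne W_i\subsetneq A_i$.
\end{enumerate}
\end{prop}

\begin{proof}
The conormal variety of $Z\subset A$ surjects onto $H^0(A,\Omega^1_A)$ unless $Z$ is invariant under a nonzero abelian subvariety \cite[\S3]{DHL}. By (a) and Proposition~\ref{prop:lagrangian}, each component $\Lambda$ of $\Ss(f)$ is therefore invariant under some simple $B_\Lambda\subset A$, and its covectors vanish on $B_\Lambda$. One component $\Lambda_0$ maps onto $f(X)$. Hence $f(X)$ contains a translate of $B_{\Lambda_0}+B_\Lambda$ for every $\Lambda$.

Suppose that all $B_\Lambda$ are isogenous to a single $S$. Choose $q:A\to S$ nonzero on each of them. Then no nonzero form from $S$ occurs in $\Ss(f)$, so $q\circ f$ is smooth, contrary to assumption. Thus some $B_\Lambda$ is not isogenous to $B_{\Lambda_0}$, and $\dim f(X)\ge\delta(A)$.

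If equality holds, we may assume $f(X)=A=B_1+B_2$. The only simple subvarieties of $A$ are $B_1$ and $B_2$, which gives (2). For each $x$, the linear space $\ker df_x^*$ lies in $V_1\cup V_2$, hence in $V_1$ or in $V_2$. Since $V_1\cap V_2=0$, this gives (3).

It remains to show that $Y\to A$ is \'etale, where $X\xrightarrow{g}Y\to A$ is the Stein factorization. Otherwise let $R\subset Y$ be a component of the ramification divisor. The set $g^{-1}(R)$ is connected and contained in $C$, say in $C_1$. Then the image of $R$ in $A$ contains a fiber of $p_1$.

The cover $Y\to A_1\times A_2$ is \'etale over $(A_1\setminus W_1)\times(A_2\setminus W_2)$. It is therefore dominated by a product $Y_1\times Y_2$ of irreducible normal finite covers of the $A_i$. The preimage of $R$ contains some $\{y_1\}\times Y_2$, and the preimage of $g(C_2)$ contains some $Y_1\times\{y_2\}$. So $R$ meets $g(C_2)$, contradicting $C_1\cap C_2=\varnothing$.
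\end{proof}

\section{Nowhere vanishing $1$-forms on conic fibrations}

In this section $X$ is smooth projective, $f:X\to A$ satisfies (1)--(3) of Proposition~\ref{prop:types}, and the general fiber of $f$ is $\PP^1$. Let $d_i=\dim A_i=\dim B_i$, and let $\alpha\in\operatorname{Br}\CC(A)$ be the class of the generic fiber.

\begin{thm}\label{thm:conic}
$X$ has a smooth projective birational model which is smooth over $A_1$ or $A_2$, except possibly when $\alpha$ is unramified, one $d_i$ equals $2$, and the other is at least $3$.
\end{thm}

Fix a very ample divisor $H$ whose class is general, and let $h$ be its degree on the general fiber. Let $\lambda$ be a rational number slightly larger than $2/h$. Let $X'$ and $Y'$ be the ample models over $A$ of $K_X+\lambda H$ and of $L=K_X+\frac2hH$. By \cite{BCHM} and \cite[Theorem 3.3]{HM13}, the generality of $H$ ensures that $X'$ is the output of a $(K_X+\lambda H)$-MMP and that $\pi:X'\to Y'$ is a Mori fiber space. In particular, $X\dashrightarrow X'$ is a local isomorphism outside the stable base locus of $K_X+\lambda H$.

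\subsection{Lines and branches}

We work with analytic germs along a fiber $X_y$, over a small neighborhood $N$ of $y$. By Artin approximation, the models and line bundles below are also defined over an \'etale neighborhood of $y$.

For any projective morphism $g$ of smooth varieties with general fiber $\PP^1$ we have $R^jg_*\cO=0$ for $j>0$ \cite[Theorem 7.1]{Kol86}. So the Picard group of the germ is $H^2(g^{-1}(y),\Z)$. A numerically trivial line bundle on the germ is trivial. Indeed, it is represented by a vertical divisor. This divisor is a pullback by the negativity lemma, since fibers in codimension $1$ have a component of multiplicity one.

A \emph{line} is a component $\ell$ of $X_y$ not contained in $C$. A local section $\Sigma$ through $\ell\setminus C$ is a divisor, and $R^1f_*\cO_X=0$ shows that $\cO(\Sigma)$ is generated by two sections. These define a birational morphism $\rho_\ell:X\to\PP^1\times N$, the \emph{chart} of $\ell$. It maps $\ell$ isomorphically onto $\PP^1\times\{y\}$, is an isomorphism near $\ell\setminus C$, and contracts all other components of $X_y$ to points. Its positive-dimensional fibers over $y$ are the \emph{branches} of $\ell$. They are connected and cover $C\cap X_y$.

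Take $H$ general in its linear system. A general fiber near $X_y$ meets $H$ in $h$ points. The \emph{weight} of a branch $b$ is the number of these points near $b$. Equivalently, it is the multiplicity of $\rho_\ell(b)$ in $(\rho_{\ell*}H)|_{\PP^1\times\{y\}}$. The weights of the branches of $\ell$ add up to $h-H\cdot\ell<h$.

Call a branch \emph{light} if its weight is less than $h/2$. Call a point of $C$ \emph{heavy} if it lies in no light branch. Let $Z_i\subset p_i^{-1}(W_i)$ be the image of the heavy points of $C_i$.

\begin{lemma}\label{lem:prune}
The sets $Z_1$ and $Z_2$ are closed and disjoint. Near any $y$, contracting the maximal light branches of $X_y$ gives a smooth germ $g:X^\flat\to N$ whose critical points over $y$ are the heavy points. The image of $H$ is $g$-ample, and $X'$ and $Y'$ are also the corresponding ample models of $X^\flat$.
\end{lemma}

\begin{proof}
By semicontinuity of multiplicities, critical points near a light branch lie in light branches. So $Z_i$ is closed. Suppose $X_y$ contains points $x_1\in C_1$ and $x_2\in C_2$. Since $X_y$ is connected, a shortest chain of lines and connected components of $C\cap X_y$ joining them contains a line. The $x_i$ lie in different branches of this line, and one of these branches is light. Hence $Z_1\cap Z_2=\varnothing$.

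Let $b,b'$ be branches of distinct lines $\ell,\ell'$. If $\ell'\not\subset b$, then $\ell\cup b$ lies in a single branch of $\ell'$. If $\ell'\subset b$ and $\ell\subset b'$, then $b\cup b'=X_y$, and the two weights add up to at least $h$. So two light branches are nested or disjoint. We may therefore contract each maximal one by gluing in its chart.

The pullback of the image of $H$ differs from $H$ by an effective exceptional divisor. This divisor meets the uncontracted components of $X_y$ only at finitely many points of lines, which gives ampleness. At the image of a light branch, the multiplicity of $\lambda H$ is less than $1$. Hence $K_X+\lambda H$ and $L$ are the pullbacks of their images plus effective exceptional divisors, and the ample models are unchanged.
\end{proof}

We keep the letters $H$ and $L$ for the images on $X^\flat$. Over a nearby point $y'$, the map $X\to X^\flat$ contracts only light branches, so $X^\flat$ dominates the model attached to $y'$. If $y\notin Z_1\cup Z_2$, then $X^\flat=X'$ is a $\PP^1$-bundle.

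Every fiber of $p_1$ meets every fiber of $p_2$. Exchanging the indices if necessary, \emph{we assume from now on that $Z_2$ contains no fiber of $p_2$.}

\subsection{Removing the second type of singularity}

Choose a $\mu$-stratification of $A_i$ adapted to $W_i$, with $\Ss(p_i\circ f)$ contained in the union of the conormal bundles of the strata. Pull it back to $A$. If $y\in Z_i$, all critical points of $g:X^\flat\to N$ lie in $C_i$. This gives the first of the following two facts; see \cite[Propositions 5.4.4 and 8.4.1]{KS}.
\begin{enumerate}
\item[(S)] The sheaves $R^jg_*\Z$ are locally constant along the stratum $T$ through $y$. If we write $N=N_0\times T$, then $X^\flat\to T$ is smooth.
\item[(E)] Let $N=N_0\times T$ be any decomposition for which $X^\flat\to T$ is smooth, with central fiber $X_0^\flat$. Let $\Theta$ be a $g$-ample $\Q$-divisor such that $K+\Theta$ has nonnegative degree on the general fiber. For $m$ sufficiently divisible, every section of $m(K+\Theta)$ on $X^\flat_0$ extends to $X^\flat$.
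\end{enumerate}
The second is the extension theorem \cite[Theorem 6.3]{HM10}, with a general ample boundary, applied to one coordinate hyperplane of $T$ at a time.

Let $\ell_j$ be the $1$-dimensional components of $X_y^\flat$, whether or not they are lines. Choose disjoint divisors $D_j$ such that $D_j$ meets $X^\flat_y$ only at a general point of $\ell_j$, transversally to $\ell_j$. They are finite and flat over $N$. If $D^+$ and $D^-$ are disjoint effective combinations of the $D_j$, then $Rg_*\cO(D^+-D^-)$ is the complex of vector bundles
\begin{equation}\label{eq:complex}
g_*\cO(D^+)\longrightarrow g_*\cO_{D^-}.
\end{equation}
Its formation commutes with restriction to $X_0^\flat$.

\begin{lemma}\label{lem:class}
Let $y\in Z_i$ and $s\in\Pic X^\flat$. Suppose that, over some nearby point of the stratum $T$, $s$ is the class of a section through a line. Then $s\sim\sum_j(s\cdot\ell_j)D_j$. If $s$ is nef, it is the class of a section through a line over $y$.
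\end{lemma}

\begin{proof}
The classes $s^2$ and $s\cdot H$ vanish in the stalk of $R^4g_*\Z$ at the nearby point, hence also at $y$ by (S). By the Hodge index theorem, $s$ is numerically trivial on every surface in $X_y^\flat$. It is therefore numerically trivial on every component of dimension at least $2$, which proves the first claim. If $s$ is nef, the sum is effective of degree $1$ over $N$, so it is a section.
\end{proof}

\begin{prop}\label{prop:remove}
Over $A\setminus Z_1$, the variety $X'$ is a $\PP^1$-bundle, and $X\to X'$ is locally the chart of a line.
\end{prop}

\begin{proof}
Call $y$ \emph{good} if $X^\flat\dashrightarrow X'$ is the chart of a line. Points outside $Z_1\cup Z_2$ are good. Suppose some $y\in Z_2$ is not good, and choose it in a stratum $T$ of maximal dimension. Then all nearby points outside $Z_2\cap T$ are good.

Since $Z_2$ contains no fiber of $p_2$, it is nowhere dense in each stratum. Applying the smoothness in (S) along each stratum shows that $g^{-1}(Z_2)$ has codimension at least $2$ in $X^\flat$. So the pullback of $-K_{X'}$ from the complement extends to a line bundle on $X^\flat$. Its class is divisible by $2$ at general points of $T$, hence at $y$. Write it as $2s$. At good points, $s$ is the pullback of $\cO(1)$ under the chart. By Lemma~\ref{lem:class}, $s\sim D^+-D^-$.

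Put $\epsilon=\lambda h-2>0$. Then
\[
K+\lambda H\sim_\Q\epsilon(s+E),
\]
where $E$ is effective and, outside $g^{-1}(Z_2)$, exceptional over $X'$. Thus $g_*\cO(ms+mE)=g_*\cO(ms)$ for divisible $m$. Also $E$ does not contain $X_0^\flat$. By (E), every section of $ms$ on $X_0^\flat$ extends to $X^\flat$.

Apply \eqref{eq:complex} to $mD^\pm$. The extension property says that the cokernel $\mathcal Q=R^1g_*\cO(ms)$ satisfies $\operatorname{Tor}_1^{\cO_T}(\mathcal Q,\CC)=0$. Hence $\mathcal Q$ is flat over $T$. It vanishes at good points, so it is supported on $Z_2\cap T$. Therefore $\mathcal Q=0$.

If $s\cdot\ell_j<0$, then sections of $\cO(mD^+)$ are constant on $\ell_j$. For $m\ge2$ they cannot surject onto the functions on $mD^-\cap\ell_j$, contradicting $\mathcal Q=0$. So $s$ is nef. By Lemma~\ref{lem:class} it defines a chart, which is the ample model of $s+E$. Thus $y$ is good after all.
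\end{proof}

\subsection{Smooth models}

Let $U=A_1\setminus W_1$, and let $P$ be the $\PP^1$-bundle obtained by restricting $X'$ to $p_1^{-1}(U)$. For $u\in U$, its restriction $P_u$ is a $\PP^1$-bundle on a translate of $B_2$. Write $\ad P_u$ for the rank $3$ bundle of vertical vector fields.

\begin{lemma}\label{lem:c2}
There is $\nu\in\NS(B_2)_\Q$ with $c_2(\ad P_u)=-\nu^2$ in rational cohomology. If $\alpha$ is ramified, we may take $\nu=0$.
\end{lemma}

\begin{proof}
Let $W$ be a component of $W_1$. If $\alpha$ is ramified, choose $W$ so that it is ramified along $p_1^{-1}(W)$, as Proposition~\ref{prop:remove} allows. Let $F=p_1^{-1}(w)$ for general $w\in W$. It suffices to extend $P$ across a neighborhood of $F$, after an \'etale cover, so that it has a section over $F$. Indeed, if that section has normal bundle $\mathcal N$, then $\ad P|_F$ has graded pieces $\mathcal N,\cO,\mathcal N^{-1}$.

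Suppose $W$ is a divisor, and let $y\in F\cap Z_1$. By (S), $X^\flat$ is a smooth family of surfaces. Vertical $(-1)$-curves deform, so we may successively blow down those of $H$-degree less than $h/2$. In a reducible fiber, the multiplicities of the $(-1)$-curves add up to at least $2$. So we end with a smooth fiber or with two lines of degree $h/2$. In both cases the result is the ample model $X'$. Hence the fibers of $X'$ along $F$ are all smooth or all pairs of lines.

In the case of pairs, pass to an \'etale double cover and contract one of the two lines. The node gives the required section. The tangent lines to the two components at the node have tensor product $\cO(p_1^{-1}W)|_F$, which is trivial. So their classes are $\nu$ and $-\nu$. If $\alpha$ is ramified, we are in this case and monodromy along $p_1^{-1}(W)$ exchanges the two lines. Then $\nu=0$.

Suppose next that $W$ has codimension at least $2$, and let $y\in F\cap Z_1$. We claim that $X_y^\flat$ contains a line. This holds by construction if $X^\flat\ne X$. Otherwise, note that the open set $f(X\setminus C)$ meets $F$, because a fiber meeting both $C_1$ and $C_2$ is not contained in $C$. So there is a line over a general point of the stratum. Extend the class $s$ of a section through it to $y$ by (S), and apply Lemma~\ref{lem:class}.

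Let $m_j$ be the degree of $D_j$ over $N$. By \eqref{eq:complex}, the direct images of $\pm(D_j-m_js)$ are reflexive of rank $1$, hence trivial. The product of their generators is a function on $N$ with no zeros outside $p_1^{-1}(W)$, hence a unit. Thus $D_j\sim m_js$, so $s$ is nef, and the claim follows. The chart of this line extends $P$, and these local extensions glue by Hartogs' theorem.

In all the remaining cases, then, $P$ extends across $F$ and $X\to P$ is locally a chart. Over a general $y\in F$ this chart has at least one branch, since $y\in f(C_1)$. The images of the branches sweep out a multisection $\Phi\subset P|_F$ which is finite over $F$. It suffices to show that its normalization is \'etale over $F$.

Apply the decomposition theorem to $Rf_*\Q$. The summands with full support are constant, and each other simple summand is supported in some $p_i^{-1}(W_i)$. Those supported in $p_1^{-1}(W_1)$ have singular support in $A\times V_1$ by Proposition~\ref{prop:types}(2), so they are locally constant along $F$. Thus the restriction of $R^2f_*\Q$ to a dense open subset of $F$ extends to a local system on $F$. The branches $b$ give independent nonzero subspaces $H_2(b,\Q)\subset H_2(X_y,\Q)$. So local monodromy around any divisor of $F$ fixes every branch, and purity of the branch locus finishes the proof.
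\end{proof}

Call a morphism \emph{locally trivial} if it is a product analytically locally on the source. Functorial resolution commutes with smooth morphisms \cite[Theorem 3.36]{Kol07}. Together with Artin approximation, this shows that resolving the source of a locally trivial morphism to a smooth variety gives a smooth morphism.

\begin{prop}\label{prop:bogomolov}
If $d_2\ne2$ or $\alpha$ is ramified, then $X$ has a smooth projective birational model which is smooth over $A_2$.
\end{prop}

\begin{proof}
If $f$ has a rational section, we may take $A\times\PP^1$. So assume that it has none.

Suppose $d_2\ge3$ and $\nu\ne0$. As $B_2$ is simple, the Hermitian form of $\nu$ is nondegenerate, so two of its eigenvalues have the same sign. Choose a flat K\"ahler form $\omega$ for which these two dominate the others. Then $\nu^2\omega^{d_2-2}>0$. After an isogeny, $P_u$ is the projectivization of a rank $2$ bundle, which is $\omega$-unstable by the Bogomolov inequality \cite{UY}. Its destabilizing rational section is unique, so it descends to $P_u$. These sections lie in countably many algebraic families. One of the families dominates $U$, with degree $1$ by uniqueness. This gives a rational section of $f$, a contradiction.

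Hence $c_2(\ad P_u)=0$ in all cases. After an isogeny $T\to B_2$, the geometric generic $P_u$ becomes $\PP(\mathcal V)$ with $\det\mathcal V$ trivial and $c_2(\mathcal V)=0$. A canonical rank $1$ subsheaf of $\mathcal V$ would descend to a rational section of $f$. So $\mathcal V$ is semistable, and hence homogeneous \cite{MN84}. It is then a sum of two algebraically trivial line bundles or a nonsplit self-extension of one \cite{Muk78}. The latter again has a canonical subsheaf, so $\mathcal V$ splits.

Choose a smooth projective $Y\to B_1$, generically Galois over $A_1$ with regular Galois action, over whose function field the splitting is defined. The sum map $Y\times T\to A$ is generically Galois, with group $G$ acting on each factor. Over the generic point of $Y$, the pullback of $P$ is $\bar P=\PP(\cO\oplus\mathcal L)$, where $\mathcal L$ is a line bundle on $Y\times T$ which is algebraically trivial along $T$.

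We claim that, in suitable local trivializations, the descent maps $\bar P\dashrightarrow\gamma^*\bar P$ for $\gamma\in G$ are given by elements of $\mathrm{PGL}_2(\CC(Y))$. If $\mathcal L$ is trivial along $T$, this holds because $T$ is proper. Otherwise the descent maps preserve the pair of distinguished sections. They are then given by rational sections of $\gamma^*\mathcal L\otimes\mathcal L^{\pm1}$ pulled back from $Y$, which proves the claim.

Consequently, the closure of their joint graph in the fiber product of the $\gamma^*\bar P$ is locally trivial over $T$. The group $G$ acts regularly on it. Its functorial resolution $M$ is smooth over $A_2$, and $G$ acts on $M$ over $A_2$. Linearizing the stabilizers shows that $M/G\to A_2$ is locally trivial. Since $M/G$ is birational to $X$, its functorial resolution is the required model.
\end{proof}

\begin{prop}\label{prop:threefolds}
If $d_1\le2$ and $\alpha$ is unramified, then $X'\to A_2$ is locally trivial.
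\end{prop}

\begin{proof}
By Proposition~\ref{prop:remove} we may work near $y\in Z_1$. Write $N=N_0\times T$ with $N_0$ open in $A_1$ and $T$ open in $A_2$. Then $X^\flat\to T$ is smooth. By (E), $X'$ and $Y'$ are flat over $T$, and their central fibers $X_0'$ and $Y_0'$ are the corresponding ample models of $X_0^\flat$. In particular these fibers are normal, and $X_0^\flat\dashrightarrow X_0'$ extracts no divisor.

Let $G\subset X_0^\flat$ be a prime divisor outside the stable base locus of $(K+\lambda H)|_{X_0^\flat}$. We claim that $X^\flat\dashrightarrow X'$ is a local isomorphism at its general point. If $G$ dominates $N_0$, this holds because $g$ is a $\PP^1$-bundle there. Otherwise $X\to X^\flat$ is an isomorphism at that point, and by (E) the point is outside the stable base locus on $X$. This proves the claim. Every contracted divisor therefore lies in the stable base locus and has positive discrepancy. As $X_0^\flat$ with a general ample boundary is terminal, $X_0'$ is terminal. If $d_1=1$, it is smooth and we are done.

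Let $d_1=2$. Since $\pi$ is a Mori fiber space and $\alpha$ is unramified, $\pi$ is smooth in codimension $1$ on $Y'$, and it maps no divisor into codimension $2$. We show that the same is true for $X'_0\to Y'_0$.

Let $G'\subset X_0'$ be a prime divisor not dominating $Y_0'$, let $G\subset X_0^\flat$ be its strict transform, and let $p\in\pi(G')$. Since $\Pic X^\flat=\Pic X_0^\flat$, the bundle $\cO(G)$ extends to $X^\flat$. For $m\gg0$, choose a section of $mL$ on $X_0^\flat$ which is nonzero at $p$, and multiply it by the equation of $G$. By (E), a power of this section extends to $X^\flat$. Its divisor pushes forward to a divisor $\mathcal D\subset X'$, vertical over $Y'$. By the claim above, $\mathcal D\cap X_0'=G'$ near $\pi^{-1}(p)$.

Now $\pi(\mathcal D)$ is a divisor in $Y'$, so it meets $Y_0'$ in a curve through $p$. Hence $\pi(G')$ is a curve. As $G'$ was arbitrary, $\pi$ is equidimensional near $Y_0'$. Then $\mathcal D$ is a union of fibers, and so is $G'$. Moreover $\alpha$ is trivial on the germ $N_0$, so $X_0'\to Y_0'$ has a meromorphic section. A curve of reducible conics would therefore give two distinct divisors, neither a union of fibers. Thus $X_0'\to Y_0'$ is a $\PP^1$-bundle outside finitely many points.

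The surface $Y_0'$ is the base of a Fano contraction of a terminal variety, so it has log terminal singularities \cite{Fuj99}. These are quotient singularities. Take the normalized pullback of $X_0'$ along a local uniformization $\CC^2\to Y_0'$. Away from the origin it is a $\PP^1$-bundle with a meromorphic section. This bundle is trivial, because reflexive sheaves on a smooth surface are locally free. So the pullback and $\PP^1\times\CC^2$ are isomorphic in codimension $1$. Both have relatively ample anticanonical class, so they are isomorphic.

Hence the $3$-fold $X_0'$ has isolated quotient singularities. These are rigid \cite{Sch71}, so the flat family $X'\to T$ is locally trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conic}]
Propositions~\ref{prop:bogomolov} and~\ref{prop:threefolds} leave only the case where $\alpha$ is unramified, $d_2=2$ and $d_1\ge3$.
\end{proof}

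\section{Main results}

\begin{thm}\label{thm:main}
Let $f:X\to A$ be a holomorphic map from a compact K\"ahler manifold to an abelian variety, with $\dim X\le\delta(A)$. Then some $f^*\omega$ has no zeros if and only if $X$ is smooth over a nonzero quotient of $A$.
\end{thm}

\begin{proof}
A smooth map pulls back nonzero forms to forms without zeros. If the converse fails, then Proposition~\ref{prop:types} applies with equality, and we may assume that $f$ is birational. The fiber over a point of $p_1^{-1}(W_1)\cap p_2^{-1}(W_2)$ is connected and, by Zariski's main theorem, contained in $C$. It meets both $C_1$ and $C_2$, which is impossible.
\end{proof}

\begin{thm}\label{thm:sharp}
For $n>\delta(A)$ there is a morphism $f:X\to A$ from a smooth projective $n$-fold such that some $f^*\omega$ has no zeros, but $X$ has no smooth morphism onto a nonzero abelian variety. If $A$ has no elliptic factor, $X$ can be chosen to admit no smooth blow-down.
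\end{thm}

\begin{proof}
We adapt the example of \cite{SY}. Let $B_1,B_2\subset A$ realize $\delta(A)$. Let $\Gamma$ be a curve of genus greater than $\dim A$ with simple Jacobian, and choose distinct points $c_1,c_2\in\Gamma$. Let $M_i\to B_i\times\Gamma$ be a nontrivial birational morphism from a smooth projective variety which is an isomorphism away from $B_i\times\{c_i\}$. Put
\[
X=(M_1\times_\Gamma M_2)\times\Gamma^{\,n-\delta(A)-1},
\]
and map it to $A$ through $B_1\times B_2$.

Away from $c_2$, $X$ is a product with $B_2$, and away from $c_1$ it is a product with $B_1$. So $X$ is smooth, and $f^*\omega$ has no zeros whenever $\omega$ is nonzero on both $B_i$. A map from $X$ onto a simple abelian variety factors through $B_1$, $B_2$ or $\Gamma^{n-\delta(A)}$. None of these maps is smooth, because $M_i\to B_i$ is not smooth and every $1$-form on a power of $\Gamma$ has a zero.

If $\dim B_i\ge2$, choose an irreducible divisor $D_i\subset B_i$ whose only singularity is one ordinary double point. The blow-up of $B_i\times\Gamma$ along $D_i\times\{c_i\}$ has one ordinary double point. Let $M_i$ be the blow-up of that point.

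The cone of curves of $X$ over $B_1\times B_2\times\Gamma^{n-\delta(A)}$ contains the classes of all rational curves. It has four extremal rays, two for each $i$. One is spanned by the lines in the exceptional quadric, and its contraction is singular. The other is spanned by the strict transform of the fiber through the double point, on which $K_X$ has degree $\dim B_i-2\ge0$. Neither gives a smooth blow-down.
\end{proof}

\begin{thm}\label{thm:bir}
Let $f:X\to A$ be a morphism from a smooth projective variety with $\dim X=\delta(A)+1$, and suppose that some $f^*\omega$ has no zeros. Then $X$ has a smooth projective birational model which is smooth over a nonzero quotient of $A$, except possibly when $f(X)$ is isogenous to the product of a simple abelian surface and a simple abelian variety of dimension at least $3$. In that case the conclusion holds for a finite \'etale cover of $X$.
\end{thm}

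\begin{proof}
By Proposition~\ref{prop:types}, we may assume that the general fiber of $X\to f(X)$ has dimension at most $1$. If it contains no rational curve, then $X$ has a good minimal model by \cite[Theorem 4.5]{Lai}. For such $X$ the conclusion is \cite[Theorem A]{Chu24}.

Otherwise $\dim f(X)=\delta(A)$, and Proposition~\ref{prop:types} reduces us to Theorem~\ref{thm:conic}. In its exceptional case, $\alpha$ comes from $H^2(A,\mu_2)$, so it is killed by pullback along multiplication by $2$. The resulting \'etale cover of $X$ is birational to $A\times\PP^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:bir}]
Take $A=\Alb_X$. In each case $n\le\delta(A)+1$, so Theorem~\ref{thm:main} or Theorem~\ref{thm:bir} applies. The exceptional case requires $n\ge6$ and a simple factor of dimension $2<(n-1)/2$, so it does not occur.
\end{proof}

\end{document}
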